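\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rmks}{Remarks}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ag}{\mathcal A_g}
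\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}

\title{Height bounds without degeneration and the Zilber--Pink conjecture for curves through a CM point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Papas bounded, polynomially in the degree, the height of the strongly exceptional points of a Hodge generic one-parameter family of abelian varieties with a degeneration of toric rank at least two. We prove such a bound on the whole Hodge locus, with no degeneration, as soon as one fiber has complex multiplication. For the fibers whose Hodge group has a small normalizer we need neither a degeneration nor a CM fiber.

We deduce the Zilber--Pink conjecture for Hodge generic curves over $\Qb$ in $\Ag$, $g\geq3$, or in $Y(1)^n$ that pass through a special point. We also deduce that on every Hodge generic curve over $\Qb$ in $\Ag$, $g\geq 3$, all but finitely many points with endomorphism ring $\Z$ are Hodge generic.
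\end{abstract}

\section{Introduction}

The starting point of this paper is the following theorem of Papas. It extends a result of Andr\'e \cite[Ch.~X]{And89} to partially multiplicative degenerations.

\begin{theorem}[{\cite[Theorem 1.2]{Pap22}}]\label{papas}
Let $X\to S$ be a Hodge generic family of abelian varieties over a curve defined over a number field $K$. Suppose that it has semiabelian reduction of toric rank at least $2$ at a boundary point of $S$. Then its strongly exceptional points satisfy $h(s)\leq c_1[K(s):K]^{c_2}$, with $c_1,c_2$ independent of $s$.
\end{theorem}

Strong exceptionality is a list of conditions on $\End(X_s)$, some of which involve the reductions of the degenerate fiber. For completely multiplicative degenerations, Daw and Orr \cite{DO23} treat all unlikely endomorphism rings. Urbanik \cite{Urb} treats the fibers with a CM factor when there are two independent vanishing cycles. These results use G-functions centered at the boundary, so they do not apply to complete curves.

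One can also center the G-functions at a smooth fiber, as Beukers \cite{Beu} and Andr\'e \cite{And95} did. The bounds obtained in this way in \cite{Pap25,DOP} depend on the number of supersingular places at which $s$ is close to the center. Two recent manuscripts of OpenAI \cite{OA1,OA2} remove this dependence for abelian surfaces whose endomorphism algebra is a quaternion algebra, and complete the Zilber--Pink conjecture for curves in $\mathcal A_2$. Papas \cite{Pap26} has adapted their method to curves in $Y(1)^3$.

\subsection{Main result}

Let $S$ be a smooth geometrically irreducible curve over a number field $K$, and let $h$ be a Weil height attached to an ample divisor on its completion. Let $X\to S$ be a principally polarized abelian scheme of relative dimension $g\geq2$ whose image in $\Ag$ is a Hodge generic curve.

\begin{defn}
A point $s\in S(\Qb)$ is \textbf{exceptional} if the Hodge group (special Mumford--Tate group) $\Hg(X_s)$ is not $\Sp_{2g}$. We write $\nu(s)$ for the dimension of the normalizer of $\Hg(X_s)$ in $\Sp_{2g}$.
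\end{defn}

\begin{theorem}\label{main}
Fix $s_0\in S(\Qb)$, and suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $X_{s_0}$ has complex multiplication, and $\Xi$ is the set of all exceptional points.
\item[(b)] $g\geq3$, and $\Xi$ is the set of $s\in S(\Qb)$ with $\nu(s)+\nu(s_0)<g(g+1)$.
\end{enumerate}
Then there are $c_1,c_2>0$ such that $h(s)\leq c_1[K(s):K]^{c_2}$ for all $s\in\Xi$.
\end{theorem}

The same proof applies to a product of two elliptic schemes.

\begin{theorem}\label{mainell}
Let $X_1,X_2$ be non-isotrivial elliptic schemes over $S$ whose geometric generic fibers are not isogenous. Suppose that both have complex multiplication at some $s_0\in S(\Qb)$. Then there are $c_1,c_2>0$ such that $h(s)\leq c_1[K(s):K]^{c_2}$ whenever $X_{1,s}$ and $X_{2,s}$ are isogenous.
\end{theorem}

\begin{rmks}
1. The curve $S$ may be complete. In (a) there is no condition on $\End(X_s)$. The bound covers Hodge classes that do not come from endomorphisms. It also covers the intersections with Humbert surfaces for $g=2$, which \cite{DO23} leaves open even under multiplicative degeneration.

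2. Part (b) bounds the points with $\nu(s)<g(g+1)/2$ in \emph{every} Hodge generic family, since one of them can serve as $s_0$.
\end{rmks}

\subsection{Towards the Zilber--Pink Conjecture}

The conjecture predicts that a Hodge generic curve in a Shimura variety has only finitely many points on special subvarieties of codimension at least $2$. We prove the following cases.

\begin{theorem}\label{zp}
Let $Z\subset\Ag$, $g\geq3$, be an irreducible Hodge generic curve over $\Qb$.
\begin{enumerate}
\item[(a)] If $Z$ contains a CM point, then only finitely many points of $Z$ lie on proper special subvarieties. Thus the Zilber--Pink conjecture holds for $Z$.
\item[(b)] In all cases, $Z$ has only finitely many points with $\nu(s)<\dim\Ag$. In particular, all but finitely many points of $Z$ with endomorphism ring $\Z$ are Hodge generic.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{zpell}
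The Zilber--Pink conjecture holds for every irreducible Hodge generic curve $Z\subset Y(1)^n$ over $\Qb$ that contains a special point.
\end{theorem}

For $n\geq4$, the earlier results \cite{HP12,DO22,DOP} assume that the curve is asymmetric or that it meets the boundary in a special way.

We have not been able to remove the CM hypothesis from Theorems \ref{main}(a) and \ref{mainell}. In particular, Theorem~\ref{main}(a) replaces the hypothesis of Theorem~\ref{papas} by a different one and does not contain that theorem. For a curve in $\Ag$ with no CM point, Theorem~\ref{zp}(b) reduces the conjecture to special subvarieties of PEL type, but does not settle it.

\subsection{Outline of the paper}

The height of $s$ is a sum of local proximities to $s_0$. At a place of proximity, the torsion of $X_s$ is identified with that of $X_{s_0}$. After the background in Section~\ref{s:back}, we show in Section~\ref{s:pos} that these identifications fall into many Galois orbits. This lets us use Runge's method on level covers in place of G-functions; compare \cite{Bom,BP}. Section~\ref{s:curves} supplies the monodromy input. In Section~\ref{s:runge} we show that a fixed finite set of primes contributes little to the height. So do the places with a Frobenius element $\tau$ for which $(s,\tau s)$ avoids a fixed finite list of curves. In Section~\ref{s:frob} we exclude all other places by choosing a level structure of bounded level. The height bounds follow in Section~\ref{s:height} and the applications in Section~\ref{s:zp}.

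Three ideas come from \cite{OA1,OA2}: comparing $s$ with a Frobenius conjugate, isolating a finite list of isogeny correspondences, and excluding these by a level structure. We use no result of those papers. What is new is the Galois-theoretic form of the argument, which needs no period relations, and the construction of the level structure for arbitrary Hodge groups. The estimate for Frobenius conjugates is related to a phenomenon studied by Levin and McKinnon \cite{LM}.

\section{General background}\label{s:back}

\subsection{Setting}

Fix $\Qb\subset\C$. We prove the two height bounds together.

In the \textbf{Siegel case}, $X$ and $\Xi$ are as in Theorem~\ref{main} and $G=\Sp_{2g}$. For $s\in\Xi$ we let $\fm_s\subset\End H_1(X_s,\Q)$ be the Lie algebra of $\Hg(X_s)$. It is a nonzero proper subalgebra of $\fg=\operatorname{Lie}G$.

In the \textbf{elliptic case}, $X=X_1\times X_2$ is as in Theorem~\ref{mainell}, $g=2$ and $G=\SL_2\times\SL_2$. We let $\Xi$ be the set of points where the two fibers are isogenous and not CM. The points where both are CM are finite in number \cite{And98}. We put $\fm_s=\End^0(X_s)$.

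The \emph{factors} of $X$ are $X$ itself in the first case and $X_1,X_2$ in the second, and likewise for $G$. The geometric monodromy is Zariski dense in $G$ \cite{And92}. By strong approximation \cite{MVW}, it surjects onto $G(\Z/n)$ when all prime factors of $n$ are large. The same holds for the Galois conjugates of the family.

Hodge classes on abelian varieties are absolute Hodge \cite{Del82}. Hence for $\tau\in\Gal(\Qb/\Q)$,
\begin{equation}\label{deligne}
\tau:V_\ell X_s\to V_\ell(\tau X_s)\quad\text{carries }\fm_s\otimes\Q_\ell\text{ to }\fm_{\tau s}\otimes\Q_\ell .
\end{equation}
Isogenies respect these spaces as well.

In Theorems \ref{main}(a) and \ref{mainell} we say that \emph{the center is CM}. We then fix a CM algebra $E\subset\End^0(X_{s_0})$ of dimension $2g$ that preserves the factors and is stable under the Rosati involution $\dagger$.

Enlarge $K$ so that $s_0$ and all endomorphisms of $X_{s_0}$ are defined over it. After removing finitely many points other than $s_0$, we may assume that $S$ is closed in an affine space with coordinates $u=(u_1,u_2,\dots)$, that $u(s_0)=0$, that $x=u_1$ is a local parameter at $s_0$, and that $X$ is closed in some $S\times\mathbb P^m$.

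For $s\in\Xi\setminus\{s_0\}$ we write
\[F=K(s),\qquad d=[F:\Q],\qquad h=\max(3,h(s)),\qquad \xi=x(s).\]
The letter $C$ denotes positive constants, which may change from line to line. They depend only on the fixed data, and never on $s$ or on a varying prime.

In the elliptic case, let $\delta_s$ be the degree of a generator of $\Hom(X_{1,s},X_{2,s})$. In the Siegel case, put $\delta_s=1$. The stable Faltings height satisfies $h_{\rm Fal}(X_s)\leq Ch$ \cite{Fal}, so the isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} gives
\begin{equation}\label{delta}
\delta_s\leq(dh)^C.
\end{equation}

\subsection{Places and sizes}

A \emph{place} $v$ is an absolute value on $\Qb$ extending a standard one on $\Q$. Galois acts by $|\sigma\alpha|_{\sigma v}=|\alpha|_v$. We integrate over places with the Galois invariant measure that gives mass $1$ to the places above each place of $\Q$. Thus $h(\alpha)=\int\log^+|\alpha|_v$. All our integrals are finite weighted sums over the places of some number field. Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. The norm $\|\cdot\|_v$ is the maximum norm.

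Let $Q\geq2$. A polynomial over $\Qb$ has \textbf{size} at most $Q$ if its degree and its logarithmic projective height are at most $Q$. A closed subset of affine space has size at most $Q$ if it is the zero set of such polynomials. The number of variables is always bounded.

\begin{lemma}\label{size}
Let $W$ be a closed set of size at most $Q$.
\begin{enumerate}
\item The irreducible components of $W$, and the closures of their coordinate projections, have degree and size at most $Q^C$. The isolated points of $W$ have height at most $Q^C$.
\item If $z\in W$, $b\notin W$ and $h(b)\leq Q$, then $\int\log^+\|z-b\|_v^{-1}\leq Q^C$.
\item If $\sum f_kx^k\in\Qb[[x]]$ is a root of a nonzero polynomial in two variables of size at most $Q$, then there are $a_v\geq0$ with $\int a_v\leq Q^C$ and
\begin{equation}\label{eis}
|f_k|_v\leq e^{(k+1)a_v}\quad\text{for all }k\text{ and }v.
\end{equation}
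\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is a standard consequence of the arithmetic B\'ezout theorem and of the equations furnished by the Chow form \cite{BGS,KPS}. Part 3 is the quantitative Eisenstein theorem \cite{Sch}. For part 2, take a defining polynomial $P$ with $P(b)\neq0$. The polynomial $P(b+w)/P(b)$ in $w$ has constant term $1$ and size at most $Q^C$, and it vanishes at $w=z-b$. So if $\|z-b\|_v<1$, then $\|z-b\|_v^{-1}$ is at most the largest absolute value of its coefficients, times the number of monomials when $v$ is archimedean. Now integrate.
\end{proof}

\subsection{Thin sets}

Call a subset of $G(\Z_\ell)$ \textbf{thin} if it lies in the zero set of a polynomial over $\Qb_\ell$, of degree at most $C$, that does not vanish identically on $G$. Our thin sets will lie in non-dense members of constructible families of subsets of $G$. These families are defined over $\Q$ independently of $s$ and $\ell$, and their parameters are matrices and subspaces such as $\fm_s$. So the degree bound is uniform.

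\begin{lemma}\label{thin}
The image in $G(\F_\ell)$ of a thin set has at most $C|G(\F_\ell)|/\ell$ elements.
\end{lemma}

\begin{proof}
Over $\Z$, the big Bruhat cell is a product of copies of $\mathbb A^1$ and $\mathbb G_m$. On it, the polynomial becomes a nonzero Laurent polynomial of bounded degree. Scale it to be integral with nonzero reduction. That reduction has at most $C\ell^{\dim G-1}$ zeros over $\F_\ell$. The complement of the cell has at most $C\ell^{\dim G-1}$ points.
\end{proof}

\section{Torsion points near the center}\label{s:pos}

\subsection{Proximity and positions}

Let $\hat u(x)$ be the Taylor expansion of $u$ at $s_0$. By the implicit function theorem and Hensel's lemma, there are $r_v\in(0,1]$ such that $\|u(s)\|_v<r_v$ implies that $\hat u(\xi)$ converges $v$-adically to $u(s)$. We take $r_v$ to depend only on the place of $\Q$ below $v$, and to be $1$ for almost all of these. Put
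\[\lambda_v=\log^+\bigl(r_v/\|u(s)\|_v\bigr).\]
This is a local height of $s$ for the divisor $s_0$, so $\int\lambda_v\leq Ch$. It is invariant under $\Gal(\Qb/F)$.

\begin{defn}
A \textbf{position} of level $n$ is an isomorphism $\iota:X_s[n]\to X_{s_0}[n]$ that respects the factors and the Weil pairings. Positions form a $G(\Z/n)$-torsor $\Omega_n$, on which $\Gal(\Qb/F)$ acts by $\iota\mapsto\sigma\iota\sigma^{-1}$. We define $\ell$-adic positions in the same way, with Tate modules. Choosing bases lets us speak of thin sets of them.
\end{defn}

Let $\ell\geq C$ be prime and put $N=|G(\F_\ell)|$. Let $Y_\ell\to S$ be the $G(\F_\ell)$-torsor over $\Qb$ of symplectic bases of the $\ell$-torsion of the factors. It is an irreducible curve. Fix $s'\in Y_\ell$ above $s$. The points above $s_0$ are the $\iota(s')$ with $\iota\in\Omega_\ell$.

\begin{lemma}\label{series}
There are a rational function $y$ on $Y_\ell$ and $\Gal(\Qb/K)$-invariant numbers $a_v\geq0$, with $\int a_v\leq\ell^C$, that have the following properties.
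\begin{enumerate}
\item The function $y$ is regular at $s'$ and above $s_0$, and it separates the $N$ points above $s_0$. The closure $W_\ell$ of the image of $(u,y)$ has size at most $\ell^C$. The number $\eta=y(s')$ has height at most $\ell^Ch$.
\item The expansion $y_\iota\in\Qb[[x]]$ of $y$ at $\iota(s')$ satisfies \eqref{eis}.
\item Call $v$ \textbf{close} if $\lambda_v>a_v+\epsilon_v\log4$. Each close $v$ determines a position $\iota_v\in\Omega_\ell$ with $\eta=y_{\iota_v}(\xi)$ $v$-adically. Moreover $\iota_{\sigma v}=\sigma\iota_v\sigma^{-1}$ for $\sigma\in\Gal(\Qb/F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite complete system of addition laws for $X/S$. Composing them $O(\log\ell)$ times gives a complete system of formulas for multiplication by $\ell$, of size at most $\ell^C$. So $X[\ell]$ is defined by polynomials of size at most $\ell^C$.

Choose a linear form on $\mathbb P^m$, with integer coefficients at most $\ell^C$, that vanishes at no point of $X_s[\ell]\cup X_{s_0}[\ell]$. We work in the corresponding affine chart. Let $y$ be a linear combination of the coordinates of the $2g$ basis points, with integer coefficients at most $\ell^C$, that separates the points above $s_0$. Lemma~\ref{size} bounds the size of $W_\ell$, and also that of the irreducible equation between $x$ and $y$. That equation gives the bound on $h(\eta)$.

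Since $X[\ell]$ is \'etale over $S$, every point of $X_{s_0}[\ell]$ extends to a unique formal section. The coordinates of these sections form a $\Gal(\Qb/K)$-stable set of at most $\ell^C$ series, each a root of a polynomial of size at most $\ell^C$. Lemma~\ref{size} gives invariant $a_v$ that work for all of them. After adding $C\epsilon_v\log\ell$, these work for the $y_\iota$ too.

At a close place the sections converge at $\xi$, and their values satisfy every algebraic relation that the series satisfy. Evaluation is therefore a homomorphism $X_{s_0}[\ell]\to X_s[\ell]$ that respects the factors and the Weil pairings. Let $\iota_v$ be its inverse. Both assertions of part 3 follow from the construction.
\end{proof}

\subsection{Galois orbits of positions}

\begin{lemma}\label{orbits}
Let $\ell\geq C$ be a prime not dividing $\delta_s$, let $O\subset\Omega_\ell$ be an orbit of $\Gal(\Qb/F)$, and let $G_j$ be a factor of $G$. Then $O$ contains at most a proportion $C/\ell$ of each $G_j(\F_\ell)$-orbit. In particular $|O|\leq CN/\ell$.
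\end{lemma}

\begin{proof}
In the Siegel case, let $\mathcal N_s\subset G$ be the normalizer of $\fm_s$. Let $\mathcal N_0\subset G$ be the centralizer of $E$ under (a), and the normalizer of $\Hg(X_{s_0})$ under (b). Lift an element of $O$ to an $\ell$-adic position $\iota$. An element $\sigma\in\Gal(\Qb/F)$ acts on the two Tate modules by similitudes with the same multiplier. Dividing both by a square root of the multiplier and using \eqref{deligne}, we get
\[\sigma\iota\sigma^{-1}\in\mathcal N_0(\Qb_\ell)\,\iota\,\mathcal N_s(\Qb_\ell).\]
We have $\dim\mathcal N_0+\dim\mathcal N_s<\dim G$. Under (b) this is clear. Under (a) it holds because $\dim\mathcal N_0=g$, while a proper subalgebra of $\mathfrak{sp}_{2g}$ has codimension at least $2g-1>g$. So $O$ is the reduction of a thin set, and Lemma~\ref{thin} applies.

In the elliptic case, identify $X_{1,s}[\ell]$ with $X_{2,s}[\ell]$ by the generating isogeny. Then $\sigma$ acts on them by $b$ and $\pm b$. It acts on $X_{s_0}[\ell]$ by a pair $(a_1,a_2)$ in a fixed product of Cartan subgroups, with $\det a_1=\det a_2$. It sends $(\iota_1,\iota_2)$ to $(a_1\iota_1b^{-1},\pm a_2\iota_2b^{-1})$. If one component of the result is prescribed, then $(a_1,a_2)$ determines $b$. The result then depends only on the sign and on $(a_1,a_2)$ modulo common scalars. This leaves at most $2(\ell+1)^2$ possibilities, whereas $|\SL_2(\F_\ell)|=\ell^3-\ell$.
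\end{proof}

\section{Curves in a product of conjugates}\label{s:curves}

Let $\rho:K\to\Qb$ be an embedding and $\rho X\to\rho S$ the conjugate family. Let $\Gamma\subset S\times\rho S$ be a closed irreducible curve that dominates both factors.

\begin{defn}
We call $\Gamma$ an \textbf{isogeny curve} if there is an isogeny $\varphi:\rho X\to X$ over some smooth connected curve $\tilde\Gamma$ that is finite and surjective over $\Gamma$. We call it \textbf{central} if in addition $(s_0,\rho s_0)\in\Gamma$.
\end{defn}

The generic factors have endomorphism ring $\Z$ and are pairwise non-isogenous. So $\varphi$ maps factors to factors, and $\varphi^\dagger\varphi$ is a positive integer on each factor.

\begin{lemma}\label{finite}
There are only finitely many central isogeny curves.
\end{lemma}

\begin{proof}
Let $\cD$ be the Hermitian domain of $G$, and let $\Pi,\Pi'$ be local period maps at $s_0,\rho s_0$. Their images are irreducible germs of analytic curves. Let $\Lambda$ be the group of automorphisms of $\cD$ that fix $\Pi(s_0)$ and preserve the first germ. It is a closed subgroup of the compact isotropy group, since preserving the ideal of the germ can be tested on finite jets.

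An element of $\operatorname{Lie}\Lambda$ is a vector field tangent to the germ. By analytic continuation it is tangent to the period map along the whole universal cover of $S$. The elements of $\fg_\C$ with this property form a monodromy invariant subspace, hence an ideal. This ideal is zero, because $\dim\cD>1$ in the Siegel case and both coordinates vary in the elliptic case. So $\Lambda$ is finite.

On a branch of a central isogeny curve at $(s_0,\rho s_0)$ we have $\Pi(a)=\gamma\Pi'(b)$ for some automorphism $\gamma$ of $\cD$. This $\gamma$ carries the second germ onto the first, so there are at most $|\Lambda|$ choices for it. For each choice the equation has finitely many branches, and a branch determines $\Gamma$.
\end{proof}

\begin{lemma}\label{goodprime}
Suppose that $\Gamma$ has size at most $Q$ and is not an isogeny curve. Then there is a factor $G_j$ of $G$ with the following property. For all primes $\ell$ outside a set of at most $Q^C$ primes, the monodromy of $X\times\rho X$ over the normalization of $\Gamma$, taken modulo $\ell$, contains $1\times G_j(\F_\ell)$.
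\end{lemma}

\begin{proof}
We first show that the integral monodromy group has generators whose entries are at most $\exp(Q^C)$. Fix finite covers of $S(\C)$ and $\rho S(\C)$ by semialgebraic open sets $U_a$ and $U'_b$, on which the local systems are trivialized. Only finitely many transition matrices occur. Let $\Gamma^\circ$ be the smooth locus of $\Gamma$. The connected components of the sets $\Gamma^\circ\cap(U_a\times U'_b)$ cover $\Gamma^\circ(\C)$. There are at most $Q^C$ of them, by the Milnor--Thom bound for semialgebraic sets \cite{Mil}. Form the graph with these components as vertices and the components of their pairwise intersections as edges. A spanning tree gives generators that are products of at most $Q^C$ transition matrices.

Call two factors $V,V'$ of the local system \emph{linked} if $(\tr_V\gamma)^2=(\tr_{V'}\gamma)^2$ for all $\gamma$ in the monodromy group. In that case the traces agree on a congruence subgroup. So $V_\Q$ and $V'_\Q$, being absolutely irreducible, become isomorphic on a finite cover. The space of homomorphisms between them is one-dimensional. By the theorem of the fixed part \cite{Del71} it has type $(0,0)$, so the two factors are isogenous on that cover. Distinct factors of $\rho X$ are therefore not linked. As $\Gamma$ is not an isogeny curve, some factor $V$ of $\rho X$ is linked to no other factor $V'$ of $X\times\rho X$. Let $G_j$ correspond to $V$.

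Consider the linear span of the words of length at most $k$ in the generators and their inverses, acting on $V^{\otimes2}\oplus V'^{\otimes2}$. It is stationary from some $k\leq C$ on. So for each $V'$ there is a $\gamma$ for which $(\tr_V\gamma)^2-(\tr_{V'}\gamma)^2$ is a nonzero integer of absolute value at most $\exp(Q^C)$. Discard the primes dividing these integers, and the primes $\ell\leq Q^C$.

Let $M$ be the monodromy group modulo a remaining prime. Its image in each factor has index less than $\ell$, since the projections of $\Gamma$ have degree at most $Q^C$. Each factor is generated by elements of order $\ell$, so $M$ surjects onto it. The kernel of $M$ on $V'$ then has normal image in $G_j(\F_\ell)$. Suppose this image were central. Then the two projective representations would differ by an automorphism of the projective symplectic group over $\F_\ell$. Such an automorphism is conjugation by a similitude, so the squared traces would be congruent, contrary to the choice of $\ell$. Hence each kernel surjects onto $G_j(\F_\ell)$. This group is perfect, so the iterated commutator of the kernels also surjects onto it. That commutator is trivial on every $V'$.
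\end{proof}

\section{Runge estimates}\label{s:runge}

\subsection{An auxiliary polynomial}

\begin{lemma}\label{aux}
Let $Q\geq2$, let $L,N,T\leq Q$ be positive integers, and let $z=(\xi_1,\xi_2,\eta_1,\eta_2)\in\Qb^4$. Suppose given:
\begin{itemize}
\item a set $\cB$ of at most $Q$ pairs of power series satisfying \eqref{eis}, with $\int a_v\leq Q$;
\item a polynomial $R\in\Qb[x_1,x_2]$, zero or of size at most $Q$, with $R(\xi_1,\xi_2)=0$;
\item a set $\cV$ of places and numbers $\lambda_v\geq0$ such that, at every $v\in\cV$ with $\lambda_v>a_v+\epsilon_v\log4$, we have $|\xi_i|_v\leq e^{-\lambda_v}$ and $\eta_i=f_i(\xi_i)$ for some $(f_1,f_2)\in\cB$;
\item a set $\cM$ of monomials, of degree at most $L$ in each of $x_1,x_2$ and at most $N$ in each of $y_1,y_2$, with
\[|\cM|>|\cB|\cdot\dim\Qb[x_1,x_2]/\bigl(R,(x_1,x_2)^T\bigr).\]
\end{itemize}
Then the span of $\cM$ contains a nonzero $P$ of size at most $Q^C$ such that either $P(z)=0$ or
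\begin{equation}\label{runge}
T\int_\cV\lambda_v\leq L\bigl(h(\xi_1)+h(\xi_2)\bigr)+N\bigl(h(\eta_1)+h(\eta_2)\bigr)+Q^C.
\end{equation}
\end{lemma}

\begin{proof}
If $R\ne0$, scale it so that one coefficient is $1$. By the dimension inequality there are $P\neq0$ and polynomials $A_f$ of degree less than $T$ such that every series
\[\Phi_f=P\bigl(x_1,x_2,f_1(x_1),f_2(x_2)\bigr)-RA_f\qquad(f\in\cB)\]
vanishes to order at least $T$. These conditions are linear in $(P,(A_f))$. The numbers of equations and unknowns, and the heights of the coefficients, are at most $Q^C$. By Cramer's rule the solution space has a basis of height at most $Q^C$. Take a basis vector with $P\neq0$.

By \eqref{eis}, the coefficients of $\Phi_f$ in total degree $k$ are at most $e^{c_v}(2^{\epsilon_v}e^{a_v})^k$, where $c_v\geq0$ and $\int c_v\leq Q^C$. Let $v\in\cV$ satisfy $\lambda_v>a_v+\epsilon_v\log4$. Then $P(z)=\Phi_f(\xi_1,\xi_2)$ for some $f$. Summing the series and enlarging $c_v$, we obtain
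\[\log|P(z)|_v\leq c_v+T(a_v+\epsilon_v\log2)-T\lambda_v.\]
At all other places we use the trivial bound
\[\log|P(z)|_v\leq c_v+\sum_{i}\bigl(L\log^+|\xi_i|_v+N\log^+|\eta_i|_v\bigr).\]
The places of $\cV$ among the latter contribute at most $Q+\log4$ to $\int_\cV\lambda_v$. If $P(z)\neq0$, the product formula gives \eqref{runge}.
\end{proof}

\subsection{Places that contribute little}

For an embedding $\rho:F\to\Qb$, let $\cV_\rho$ be the set of places whose decomposition group in $\Gal(\Qb/\Q)$ contains an extension of $\rho$. Call $\rho$ \textbf{special} if $(s,\rho s)$ lies on a central isogeny curve.

\begin{prop}\label{small}
Let $\Sigma$ be a fixed finite set of places of $\Q$, and let $\Delta\geq d+\log h$. Let $\cV$ be either the set of places above $\Sigma$, or $\cV_\rho$ for a non-special $\rho$. Then
\begin{equation}\label{goal}
\int_\cV\lambda_v\leq \frac h\Delta+\Delta^C,
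\end{equation}
with $C$ independent of $\Delta$.
\end{prop}

\begin{proof}
Since $\int\lambda_v\leq Ch$, we are done whenever we find that $h\leq\Delta^C$. By \eqref{delta}, the integer $\delta_s$ has at most $C\Delta$ prime factors. So for any fixed $C_0$ there is a prime $\ell\nmid\delta_s$ with $C_0\Delta^2\leq\ell\leq\Delta^C$. We take $C_0$ large and use the notation of Lemma~\ref{series}. Let $L$ be a fixed power of $\ell$ with $Nh(\eta)\leq Lh$. In each application below, the right side of \eqref{runge} is then at most $CLh+\Delta^C$.

\medskip\noindent\emph{Step 1: the places above $\Sigma$.} They form at most $d|\Sigma|$ orbits under $\Gal(\Qb/F)$. By Lemma~\ref{orbits}, the close ones yield at most $CdN/\ell$ positions $\iota_v$. Apply Lemma~\ref{aux} with
\[z=(\xi,0,\eta,0),\quad R=x_2,\quad\cB=\{(y_{\iota_v},0)\},\quad\cM=\{x_1^iy_1^j:i\leq L,\ j<N\}.\]
We can take $T\geq L\ell/(Cd)$, so \eqref{runge} implies \eqref{goal}. Suppose instead that $P(z)=0$. The function $y$ has degree $N$ over $\Qb(S)$, so $P$ does not vanish identically on $W_\ell$. Then $(u(s),\eta)$ is an isolated point of $W_\ell\cap\{P=0\}$, and Lemma~\ref{size} gives $h\leq\Delta^C$.

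\medskip\noindent\emph{Step 2: the set $\cV_\rho$.} Fix an extension $\tau\in\Gal(\Qb/\Q)$ of $\rho$. For $v\in\cV_\rho$, the place $w=\tau^{-1}v$ lies in the $\Gal(\Qb/F)$-orbit of $v$. So if $v$ is close then $w$ is close, with $\lambda_w=\lambda_v$. Applying $\tau$ to the $w$-adic identity $\eta=y_{\iota_w}(\xi)$, we find that, $v$-adically,
\begin{equation}\label{pair}
\eta=y_{\iota_v}(\xi),\qquad\tau\eta=(\tau y_{\iota_w})(\tau\xi).
\end{equation}
The pair $(\iota_v,\iota_w)$ belongs to
\[\mathcal P=\{(\iota,\iota')\in\Omega_\ell^2:\iota\text{ and }\iota'\text{ lie in the same Galois orbit}\},\]
and $|\mathcal P|\leq CN^2/\ell$ by Lemma~\ref{orbits}.

Apply Lemma~\ref{aux} to $z=(\xi,\tau\xi,\eta,\tau\eta)$ with $R=0$, the pairs $(y_\iota,\tau y_{\iota'})$ indexed by $\mathcal P$, and the numbers $\max(a_v,a_{\tau^{-1}v})$, which equal $a_v$ on $\cV_\rho$. Use all monomials of degree at most $L$ in each $x_i$ and less than $N$ in each $y_i$. The quotient ring has dimension at most $T^2$, so we can take $T\geq L\sqrt\ell/C$. Again \eqref{runge} implies \eqref{goal}.

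Suppose instead that $P(z)=0$. The polynomial $P$ does not vanish identically on the irreducible surface $W_\ell\times\tau W_\ell$. Projecting its zero set, we find an irreducible closed set $\Gamma\subset S\times\rho S$ through $(s,\rho s)$, of dimension at most $1$ and size at most $\Delta^C$. If $\Gamma$ does not dominate both factors, then $h\leq\Delta^C$. If $(s_0,\rho s_0)\notin\Gamma$, then \eqref{goal} follows from Lemma~\ref{size}(2). In the remaining case $\Gamma$ is not an isogeny curve, because $\rho$ is not special.

\medskip\noindent\emph{Step 3: a second prime.} Fix $Q_1$, with $\Delta\leq Q_1\leq\Delta^C$, that bounds three quantities: the size of $\Gamma$, its number of branches at $(s_0,\rho s_0)$, and the size of a nonzero $R\in\Qb[x_1,x_2]$ vanishing on $\Gamma$. Choose a new prime $\ell\nmid\delta_s$ that satisfies the conclusion of Lemma~\ref{goodprime} and $C_0\Delta Q_1^2\leq\ell\leq\Delta^C$. From now on $N,L,y,\eta,z$ and $\mathcal P$ refer to this prime.

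Pull back the torsor $Y_\ell\times\tau Y_\ell$ to the normalization of $\Gamma$. Let $\Gamma'$ be a connected component with a point mapping to $(s',\tau s')$. Its group $M$ contains $1\times G_j(\F_\ell)$. Let $W'$ be the closure of its image in $W_\ell\times\tau W_\ell$. This is a component of the preimage of $\Gamma$, so it has size at most $\Delta^C$.

Above $(s_0,\rho s_0)$, the surface $W_\ell\times\tau W_\ell$ has the distinct points
\[b_{\iota,\iota'}=\bigl(0,y_\iota(0),0,\tau y_{\iota'}(0)\bigr),\]
of height at most $\Delta^C$. The cover is finite and $y$ is regular above $s_0$, so those that lie on $W'$ come from points of $\Gamma'$. Their indices therefore form at most $Q_1$ orbits of $M$. Split these into orbits of $1\times G_j(\F_\ell)$ and apply Lemma~\ref{orbits} to the second index. We find that
\[\mathcal P'=\{(\iota,\iota')\in\mathcal P:b_{\iota,\iota'}\in W'\}\quad\text{satisfies}\quad|\mathcal P'|\leq CQ_1|M|/\ell.\]

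At a close $v\in\cV_\rho$, equations \eqref{eis} and \eqref{pair} put the point $(u(s),\eta,\tau u(s),\tau\eta)\in W'$ within distance $2^{\epsilon_v}e^{2a_v-\lambda_v}$ of $b_{\iota_v,\iota_w}$. By Lemma~\ref{size}(2), summed over all pairs, the close places with $(\iota_v,\iota_w)\notin\mathcal P'$ contribute at most $\Delta^C$. We discard them.

Among the $y_1^jy_2^k$ with $j,k<N$, choose $|M|$ that form a basis of $\Qb(\Gamma')$ over $\Qb(\Gamma)$. Let $\cM$ consist of their products with $1,x_1,\dots,x_1^L$. Apply Lemma~\ref{aux} with this $\cM$, with $R$, and with the pairs indexed by $\mathcal P'$. The quotient ring has dimension at most $Q_1T$, so we can take $T\geq L\ell/(CQ_1^2)$. Then \eqref{runge} implies \eqref{goal}. Finally, suppose that $P(z)=0$. The monomials in $\cM$ are linearly independent on $W'$, so our point is isolated in $W'\cap\{P=0\}$. Hence $h\leq\Delta^C$.
\end{proof}

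\section{Excluding the remaining places}\label{s:frob}

Let $v$ be a place above a large prime $p$, with $\lambda_v>0$. Then $s$ and $s_0$ have the same reduction on a fixed smooth model, so $X_s$ and $X_{s_0}$ reduce to the same abelian variety $A$ over $\overline\F_p$. Reduction defines positions of all levels prime to $p$, which we denote by $\jmath_v$. A \emph{Frobenius element} at $v$ is an element of the decomposition group in $\Gal(\Qb/\Q)$ that induces the $p$-th power map on $\overline\F_p$.

\begin{prop}\label{marking}
There are an integer $n$ and a finite set $\Sigma$ of places of $\Q$, containing $\infty$ and the primes dividing $n$, with the following property. For every $s\in\Xi\setminus\{s_0\}$ there is a position $\iota\in\Omega_n$ such that, if $v$ is not above $\Sigma$, $\lambda_v>0$ and $\jmath_v=\iota$, then no Frobenius element at $v$ restricts to a special embedding of $F$.
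\end{prop}

\subsection{A finite group lemma}

In the Siegel case, a \emph{flag} in the $\ell$-torsion is a complete isotropic flag. In the elliptic case it is a plane $l_1\oplus l_2$, with $l_i$ a line in the $i$-th factor. Let $\bar\fm_s\subset\End(X_s[\ell])$ be the reduction of the lattice $\fm_s\cap\End H_1(X_s,\Z)$.

\begin{lemma}\label{flags}
Let $\ell\geq C$, and fix symplectic bases of the factors of $X_{s_0}[\ell]$. Let $\psi_0$ be an automorphism of $X_{s_0}[\ell]$ that maps factors to factors by similitudes and is not diagonal. Then there is an $\iota\in\Omega_\ell$ such that $\psi_0a$ normalizes $\iota\bar\fm_s\iota^{-1}$ for no diagonal similitude $a$.
\end{lemma}

\begin{proof}
Let $H$ be the group of automorphisms of $X_s[\ell]$ that map factors to factors by similitudes and normalize $\bar\fm_s$. Every $\psi_0a$ sends a coordinate flag $f$ to $\psi_0f$. So it suffices to find a coordinate flag $f$ and an $\iota$ for which $\iota^{-1}f$ and $\iota^{-1}\psi_0f$ lie in different $H$-orbits.

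Consider the Siegel case. The adjoint representation of $\Sp_{2g}(\F_\ell)$ is irreducible, so $H$ does not contain this group. By a theorem of Seitz \cite{Sei}, for $g\geq2$ and $\ell$ large, a flag-transitive subgroup of $\mathrm{PGSp}_{2g}(\F_\ell)$ contains $\mathrm{PSp}_{2g}(\F_\ell)$. As $H$ contains the scalars, it is not transitive on flags.

Write $f\sim f'$ if $\iota^{-1}f$ and $\iota^{-1}f'$ lie in the same $H$-orbit for all $\iota$. This equivalence relation is invariant under $\Sp_{2g}(\F_\ell)$ and has more than one class. The stabilizer of a class is a proper subgroup containing a Borel subgroup, so it is a proper parabolic subgroup. Hence there is a $k$ with $1\leq k\leq g$ such that equivalent flags have the same $k$-dimensional member. Each coordinate line is an intersection of isotropic coordinate subspaces of dimension $k$. So $\psi_0$ moves one of these subspaces, and any coordinate flag $f$ containing it satisfies $f\not\sim\psi_0f$.

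In the elliptic case, each coordinate line is the intersection of two coordinate flags. So $\psi_0$ sends some coordinate flag $l_1\oplus l_2$ to a different flag $l_1'\oplus l_2'$. The generating isogeny induces a nonzero map $\bar a:X_{1,s}[\ell]\to X_{2,s}[\ell]$. A flag is stable under $\bar\fm_s$ exactly when $\bar a$ maps its first line into its second, and $H$ preserves this property. We choose $\iota$ so that the first of our two flags has the property and the second does not. If $\bar a$ is invertible, this is possible because $\SL_2(\F_\ell)$ is $2$-transitive on lines. If $\bar a$ has rank one and $l_1\neq l_1'$, arrange that $\iota^{-1}l_1=\ker\bar a$ and $\iota^{-1}l_2'\neq\operatorname{im}\bar a$. If it has rank one and $l_1=l_1'$, arrange that $\iota^{-1}l_2=\operatorname{im}\bar a$ and $\iota^{-1}l_1\neq\ker\bar a$.
\end{proof}

\subsection{Proof of Proposition \ref{marking}}

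For each embedding $\rho$ of $K$ and each central isogeny curve $\Gamma$, fix $\tilde\Gamma$ and $\varphi$. A \emph{type} is a triple $\theta=(\rho,\Gamma,\tilde s_0)$ with $\tilde s_0\in\tilde\Gamma$ above $(s_0,\rho s_0)$. There are finitely many types, by Lemma~\ref{finite}. For each, fix an extension $\tau_\theta$ of $\rho$ to $\Qb$, and let $\psi_\theta=\varphi_{\tilde s_0}\circ\tau_\theta$ act on the torsion of $X_{s_0}$.

Choose $\Sigma$ so that away from it the families, the finite maps $\tilde\Gamma\to S\times\rho S$ and the isogenies $\varphi$ extend to integral models. We also require that the preimage of the section $(s_0,\rho s_0)$ be the union of the closures of the points $\tilde s_0$. Add to $\Sigma$ the primes dividing some $\deg\varphi$ and, if the center is CM, the primes that ramify in $E$. The integer $n$ will be a product of large primes chosen below independently of $s$. We add these to $\Sigma$ at the end.

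Suppose that $v\mid p$ is not above $\Sigma$, that $\lambda_v>0$, and that a Frobenius element $\tau$ at $v$ restricts to a special embedding. Lift $(s,\tau s)$ to a point $\tilde s$ of the corresponding $\tilde\Gamma$. This point is $v$-integral and has the same reduction as some $\tilde s_0$, which determines a type $\theta$. Both $\tau X_s$ and $\tau X_{s_0}$ reduce to $A^{(p)}$. On torsion prime to $p$, the map $\tau$ reduces to the relative Frobenius $A\to A^{(p)}$. Composing with the reduction of $\varphi$ gives $\psi\in\End(A)$ with
\begin{equation}\label{weil}
\psi^\dagger\psi=pm,
\end{equation}
where $m$ is, on each factor, a positive integer prime to $p$.

For $\ell\neq p$, the endomorphism $\psi$ acts on $T_\ell X_s$ as $\varphi_{\tilde s}\circ\tau$, and on $T_\ell X_{s_0}$ as $\varphi_{\tilde s_0}\circ\tau$. By \eqref{deligne},
\begin{equation}\label{norm}
\psi\text{ normalizes }\jmath_v(\fm_s\otimes\Q_\ell)\jmath_v^{-1}.
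\end{equation}
We now choose $n$ and $\iota$ so that \eqref{norm} is incompatible with $\jmath_v=\iota$.

\subsubsection*{The center is CM}

The group $\Gal(\Qb/K)$ commutes with $E$. So conjugation by $\psi$ and by $\psi_\theta$ induce on $E$ the same map
\[\alpha_\theta:E\to\End^0(X_{s_0}),\qquad e\mapsto\varphi_{\tilde s_0}\circ\tau_\theta(e)\circ\varphi_{\tilde s_0}^{-1}.\]

\emph{Types for which $\alpha_\theta$ is not the inclusion.} For each of them choose a different large prime $\ell_\theta$ that splits completely in $E$. Take symplectic bases of the factors of $X_{s_0}[\ell_\theta]$ consisting of eigenvectors for $E$. Then $\Gal(\Qb/K)$ acts by diagonal similitudes, so $\psi=\psi_\theta a$ with $a$ diagonal. Since $\ell_\theta$ is large, $\alpha_\theta$ differs from the inclusion modulo $\ell_\theta$. So $\psi_\theta$ is not diagonal. Let the $\ell_\theta$-component of $\iota$ be the position given by Lemma~\ref{flags}. The map $\psi$ is invertible on $T_{\ell_\theta}X_{s_0}$, so \eqref{norm} can be reduced modulo $\ell_\theta$. This contradicts $\jmath_v=\iota$.

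\emph{Types for which $\alpha_\theta$ is the inclusion.} Here $\psi$ commutes with $E$, so $\psi\in E$. Normalize $\ord_v$ by $\ord_v(p)=1$. For a homomorphism $\chi:E\to\Qb$, the number $\ord_v\chi(\psi)$ is a non-negative integer, because $\psi$ is integral and $p$ is unramified in $E$. By \eqref{weil},
\[\ord_v\chi(\psi)+\ord_v\bar\chi(\psi)=1.\]
So $\Phi=\{\chi:\ord_v\chi(\psi)=1\}$ is one of the $2^g$ CM types of $E$.

Fix a further large prime $\ell_*$ and an embedding $\Qb\subset\Qb_{\ell_*}$. Let $J_\Phi\in\fg_{\Qb_{\ell_*}}$ act on the $\chi$-eigenline by $1$ if $\chi\in\Phi$ and by $-1$ otherwise. On homomorphisms from the $\chi$-eigenline to the $\chi'$-eigenline, conjugation by $\psi$ acts by $\mu=\chi'(\psi)/\chi(\psi)$, and $\operatorname{ad}J_\Phi$ acts by $2\ord_v\mu$. So $\operatorname{ad}J_\Phi$ is a polynomial in $\operatorname{Ad}\psi$. By \eqref{norm}, $\jmath_v^{-1}J_\Phi\jmath_v$ lies in the normalizer of $\fm_s$ in $\fg$.

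That normalizer is a proper subspace of $\fg$. The conjugates of $J_\Phi$ span $\fg$, since $J_\Phi$ is nonzero in each simple factor. So the $\ell_*$-adic positions with this property for some $\Phi$ form a thin set. By Lemma~\ref{thin} we can take the $\ell_*$-component of $\iota$ outside the reduction of this set. The proposition then holds with $n=\ell_*\prod\ell_\theta$.

\subsubsection*{The setting of Theorem \ref{main}(b)}

Take for $n$ a single large prime $\ell_*$. By \eqref{deligne}, $\psi$ also normalizes $\Hg(X_{s_0})$. With the reductive groups $\mathcal N_0,\mathcal N_s$ of Lemma~\ref{orbits}, we therefore have, over $\Qb_{\ell_*}$,
\[\psi_1:=\psi/\sqrt{pm}\in\mathcal N_0\cap\jmath_v\mathcal N_s\jmath_v^{-1}.\]
By \eqref{weil} and the positivity of $\dagger$, the element $\psi$ is semisimple. Its characteristic polynomial is rational and $pm$ is not a square. So the eigenvalues $1$ and $-1$ of $\psi_1$ have the same multiplicity $k$. Call a semisimple element of $G$ with this property \emph{balanced}. Its centralizer is $\Sp_k\times\Sp_k\times\prod\GL_{k_i}$ with $\sum k_i=g-k$, which has dimension at most $k(k+1)+(g-k)^2$. This is at most $g^2$ if $k<g$. If $k=g$, the element is an involution and the dimension is $g(g+1)$.

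We bound the dimension of the set of triples $(\gamma_0,\gamma,\jmath)$ in which $\gamma_0\in\mathcal N_0$ is balanced, $\gamma\in\mathcal N_s$, and $\jmath$ is a symplectic isomorphism with $\gamma_0=\jmath\gamma\jmath^{-1}$. For fixed $(\gamma_0,\gamma)$, the possible $\jmath$ lie in one coset of a centralizer. So the part with $k<g$ has dimension at most
\[\nu(s_0)+\nu(s)+g^2<2g^2+g.\]
The involutions of a possibly disconnected reductive group $\mathcal N$ form finitely many conjugacy classes, each of dimension at most $(\dim\mathcal N+\operatorname{rank}\mathcal N)/2$. So the part with $k=g$ has dimension at most
\[\tfrac12\bigl(\nu(s_0)+\nu(s)+2g\bigr)+g(g+1)<\tfrac12(g^2+3g)+g^2+g\leq2g^2+g,\]
where the last step uses $g\geq3$. Since $\dim G=2g^2+g$, the positions $\jmath_v$ that can occur form a thin set. We take $\iota$ outside its reduction.\qed

\section{Height bounds}\label{s:height}

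\begin{proof}[Proof of Theorems \ref{main} and \ref{mainell}]
Let $n$ and $\Sigma$ be as in Proposition~\ref{marking}. The level cover $Y_n\to S$ is a fixed irreducible curve. Fix a point $t_0\in Y_n$ above $s_0$. Given $s\in\Xi\setminus\{s_0\}$, take $\iota$ from the proposition, and let $t=\iota^{-1}(t_0)$, a point of $Y_n$ above $s$.

Let $\lambda'_v\geq0$ be the value at $t$ of a fixed local height for the divisor $t_0$. This divisor is ample on the completion of $Y_n$, so $\int\lambda'_v\geq h/C-C$. It is contained in the pullback of $s_0$. After enlarging $\Sigma$ independently of $s$, we may therefore assume the following. Above $\Sigma$ we have $\lambda'_v\leq\lambda_v+C$. Elsewhere we have $\lambda'_v\leq\lambda_v$, and $\lambda'_v>0$ only if $t$ and $t_0$ have the same reduction, in which case $\jmath_v=\iota$.

By Proposition~\ref{marking}, every place with $\lambda'_v>0$ lies above $\Sigma$ or belongs to $\cV_\rho$ for a non-special $\rho$. There are $d$ embeddings $\rho$. So Proposition~\ref{small} gives
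\[\frac hC-C\leq(d+1)\Bigl(\frac h\Delta+\Delta^C\Bigr)\qquad\text{for all }\Delta\geq d+\log h.\]
Take $\Delta=C_1d+\log h$ with $C_1$ large. The first term on the right is then absorbed by the left side, and we get $h\leq(C_1d+\log h)^C$. If $\log h\leq d$, this is the required bound. Otherwise it bounds $h$ by a constant.
\end{proof}

\section{Some cases of the Zilber--Pink Conjecture}\label{s:zp}

We follow the strategy of Pila and Zannier \cite{PZ}. The use of height bounds and Masser--W\"ustholz estimates to produce large Galois orbits follows \cite{HP12,DO23}.

\subsection{Large Galois orbits}

The endomorphism estimate \cite{MW} bounds $|\disc\End(A)|$ polynomially in $h_{\rm Fal}(A)$ and the degree of a field of definition, for principally polarized $A$ of dimension $g$. Combined with Theorem~\ref{main}, it gives the following.

\begin{cor}
In the setting of Theorem~\ref{main}, there are $c_3,c_4>0$ such that $[K(s):K]\geq c_3|\disc\End(X_s)|^{c_4}$ for all $s\in\Xi$.
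\end{cor}

We also need a substitute for the discriminant when $\End(X_s)=\Z$.

\begin{lemma}\label{tensor}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $F$, with $\Hg(A)\neq\Sp_{2g}$. Put $\kappa=\max(2,[F:\Q],h_{\rm Fal}(A))$. Then for some $r\geq1$ there is a Hodge tensor $w\in\bigwedge^r\End H_1(A,\Z)$, not fixed by $\Sp_{2g}$, whose Hodge norm is at most $\kappa^C$.
\end{lemma}

\begin{proof}
If $\End(A_{\Qb})\neq\Z$, then \cite{MW} and Minkowski's second theorem give a non-scalar endomorphism of Rosati norm at most $\kappa^C$. We take it for $w$.

Otherwise $\fh_A=\operatorname{Lie}\Hg(A)$ is semisimple. Let $r$ be its dimension, and let $w$ generate the top exterior power of the lattice $\fh_A\cap\End H_1(A,\Z)$. This is a Hodge tensor. It is not invariant, because $\fh_A$ is not an ideal. On $\fh_A$, the Hodge inner product is the trace form twisted by an involution. So $\|w\|^2=|D|$, where $D$ is the discriminant of the trace form on the lattice. We bound $D$ in three steps.

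\emph{The span of Galois is large.} Put $\mathsf M=M_{2g}(\hat\Z)$, and let $\mathsf R\subset\mathsf M$ be the closed additive span of the image of $\Gal(\Qb/F)$. Under left multiplication, $\mathsf M$ is the Tate module of $A^{2g}$. So $\mathsf R+j\mathsf M$ is, for each $j\geq1$, the Tate module of an abelian variety $B$ isogenous to $A^{2g}$ over $F$. By \cite[Th\'eor\`eme 1.4]{GR} there is an isogeny $A^{2g}\to B$ of degree $k\leq\kappa^C$. Since $\End(A)=\Z$, its image is a left ideal of $\mathsf M$, of index $k$ in $\mathsf R+j\mathsf M$. This ideal contains $k\cdot1$, so $k\mathsf M\subset\mathsf R+j\mathsf M$. Letting $j$ run through the factorials, we find one $k\leq\kappa^C$ with $k\mathsf M\subset\mathsf R$.

\emph{A nondegeneracy criterion.} The $r$-dimensional semisimple subalgebras of $\mathfrak{gl}_{2g}$ form finitely many conjugacy classes. Let $\mathcal H$ be the closure of their union in the Grassmannian. It is defined over $\Q$. Every $\fh\in\mathcal H(\C)$ is the Lie algebra of an algebraic subgroup. Indeed, write $\fh$ as a limit along a formal arc, and take the flat closure over $\C[[t]]$ of the corresponding group. Its special fiber is smooth, since the characteristic is zero, and has Lie algebra $\fh$.

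Suppose that $\fh$ is normalized by $\gamma_1,\dots,\gamma_{4g^2}\in\GL_{2g}(\C)$ that span $M_{2g}(\C)$. The fixed space of the unipotent radical of our group is nonzero and stable under the $\gamma_i$, so it is everything. Hence the group is reductive, and the trace form on $\fh$ is nondegenerate.

\emph{The Nullstellensatz.} Fix a standard affine chart of the Grassmannian. Consider the affine variety of tuples $(\fh,(\gamma_i),(\gamma_i^{-1}))$ with $\fh\in\mathcal H$ in the chart and each $\gamma_i$ normalizing $\fh$. Let $P_1$ be the Gram determinant of the trace form in the standard basis of $\fh$. Let $P_2$ be the determinant of the $\gamma_i$, viewed as $4g^2$ vectors. We have shown that $P_2$ vanishes wherever $P_1$ does. So $cP_2^e=P_1P_3$ on this variety, where $P_3$ has integer coefficients. The positive integers $c,e$ can be chosen to depend only on $g$.

For a prime $p$, our lattice defines a $\Z_p$-point of some chart. Choose Galois elements $\gamma_i$ that form a $\Z_p$-basis of the $p$-part of $\mathsf R$. They normalize $\fh_A\otimes\Q_p$ by \eqref{deligne}. Therefore $\ord_pD\leq\ord_pc+4g^2e\ord_pk$. This holds for all $p$, so $|D|\leq\kappa^C$.
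\end{proof}

\subsection{Counting}

In this subsection $G$ is $\Sp_{2g}$ or $\SL_2^n$, and $Z$ is a Hodge generic curve in $\Ag$ or $Y(1)^n$ with Zariski dense monodromy. Let $\cD\subset\check\cD$ be the Hermitian domain and its compact dual, and let $\tilde Z$ be the preimage of $Z$ in the standard fundamental set. It is definable in $\R_{\rm an,exp}$ \cite{PS}.

Let $U$ be a fixed rational tensor representation of weight $0$. Call $(w,z)\in U_\C\times\check\cD$ \emph{unlikely} if $w\in F^0_zU$ and the map
\[\fg_\C/F^0_z\fg\to U_\C/F^0_zU,\qquad B\mapsto Bw,\]
has rank at least $2$. The dimension count in the next proof is the one used for $g=2$ in \cite{OA1}.

\begin{lemma}\label{count}
For $\varepsilon>0$ and $T\geq1$, there are at most $C_\varepsilon T^\varepsilon$ points $z\in\tilde Z$ that belong to an unlikely pair $(w,z)$ in which $w$ has integer coordinates of absolute value at most $T$.
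\end{lemma}

\begin{proof}
Otherwise \cite[Corollary 7.2]{HP16} gives a continuous path of unlikely pairs in $U_\R\times\tilde Z$ whose first component is semialgebraic and whose second is non-constant. The first component lies in a complex algebraic curve. For fixed $w$, the rank condition shows that the $z$ with $(w,z)$ unlikely form a set of codimension at least $2$ in $\check\cD$. So the second component lies in a proper algebraic subvariety of $\check\cD$. That subvariety contains uncountably many points of the preimage of $Z$ in $\cD$, hence a whole analytic component of it. But such a component is stable under a Zariski dense subgroup of $G$, so it is Zariski dense in $\check\cD$.
\end{proof}

\subsection{Application to the Zilber--Pink Conjecture}

\begin{proof}[Proof of Theorem~\ref{zp}]
The points in question are algebraic, since $Z$ and the special subvarieties are defined over $\Qb$. Let $S$ be the normalization of a component of the preimage of $Z$ in a fine moduli space. For (a), let $s_0$ lie above the CM point. For (b), let $s_0$ be any point with $\nu(s_0)<g(g+1)/2$; if there is none, the first assertion is empty. By Theorem~\ref{main}, the points $s$ in question satisfy $h_{\rm Fal}(X_s)\leq Cd^C$.

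The $K$-conjugates of $s$ give at least $d/C$ points $z\in\tilde Z$. By Lemma~\ref{tensor}, each carries a non-invariant integral Hodge tensor $w$ in $U=\bigwedge^\bullet\End(\Q^{2g})$ of Hodge norm at most $Cd^C$. The matrix lemma \cite{Aut} gives
\[\|\operatorname{Im}z\|\leq Cd\max(1,h_{\rm Fal}(X_s))\leq Cd^C.\]
On the fundamental set, the Hodge norm and the standard norm agree up to a factor polynomial in $\|\operatorname{Im}z\|$. So the coordinates of $w$ are at most $Cd^C$.

We check that $(w,z)$ is unlikely. Identify $\fg_\C/F^0_z\fg\cong\fg^{-1,1}$ with the complex symmetric $g\times g$ matrices, and let $\mathfrak k$ be the kernel of $B\mapsto Bw$. The stabilizer of $w$ in $\fg$ is a real subalgebra and a sub-Hodge structure. So $\mathfrak k$ is closed under the triple product $B_1\bar B_2B_3+B_3\bar B_2B_1$. It is a proper subspace, since $\fg^{-1,1}$ and its conjugate generate $\fg_\C$.

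Suppose that $\mathfrak k$ were a hyperplane $\{B:\tr(HB)=0\}$, with $H$ symmetric. After a unitary change of basis, $H$ is diagonal with $H_{11}\neq0$. Then $\mathfrak k$ contains $e_{12}+e_{21}$, $e_{23}+e_{32}$ and $e_{13}+e_{31}$, where we use $g\geq3$. Their triple product is $2e_{11}$, which is not in $\mathfrak k$. This contradiction shows that the rank is at least $2$.

Lemma~\ref{count} now gives $d\leq C_\varepsilon d^{C\varepsilon}$, so $d$ is bounded. Then $h(s)$ is bounded too, and Northcott's theorem gives finiteness.

It remains to show that an exceptional point with $\End(X_s)=\Z$ has $\nu(s)<g(g+1)/2$. Its Hodge group is semisimple and acts absolutely irreducibly, so $\nu(s)=\dim\Hg(X_s)$. By the classification in \cite[\S4]{Pin}, $H_1(X_s,\C)$ is the exterior tensor product of an odd number $k$ of copies of a symplectic minuscule representation of a classical simple group. Let $q$ be the dimension of that representation, so that $2g=q^k$. If $k\geq3$, then
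\[\nu(s)\leq\tfrac12kq(q+1)<\tfrac18q^k(q^k+2)=\tfrac12g(g+1).\]
If $k=1$, the representation is $\bigwedge^a$ of $\SL_{2a}$ with $a\geq3$, or a spin or half-spin representation of $\mathrm{Spin}_b$ with $b\geq11$. The inequality holds in these cases too. The closest instance is $a=3$, where it reads $35<55$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zpell}]
A constant coordinate on $Z$ would be a singular modulus, contrary to genericity. So all coordinates vary, and the monodromy is Zariski dense in $\SL_2^n$. By \cite[Theorem 2]{HP12}, only finitely many points of $Z$ lie on special subvarieties of codimension at least $2$ that have a constant coordinate. At each remaining point $s$ of the intersection, two different pairs of coordinates are isogenous.

Pass to a fine level cover and apply Theorem~\ref{mainell} to one of these pairs. We get $h(s)\leq Cd^C$. By \cite{GR}, both isogenies can then be chosen of degree at most $Cd^C$. At each conjugate of $s$, let $w$ be the pair of induced maps on homology. As above, its coordinates are at most $Cd^C$. An isogeny between the coordinates $i$ and $j$ imposes on tangent vectors a linear condition whose support is exactly $\{i,j\}$. Two such conditions with different supports are independent, so $(w,z)$ is unlikely. Lemma~\ref{count} bounds $d$, and Northcott's theorem completes the proof.
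\end{proof}

\end{document}
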